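# Greenberg's Conjecture for Cyclotomic Fields with Several Primes above $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Greenberg has conjectured that the unramified Iwasawa module over the compositum of all $\mathbb Z_p$-extensions of a number field is pseudo-null. We prove this for $\mathbb Q(\mu_m)$ and every prime $p\ge 29$ dividing $m$, provided that $p$ does not divide the class number of $\mathbb Q(\mu_{mp})^+$. The number of primes above $p$ and the minus part of the class group are arbitrary. Without the hypothesis on the class number, we bound the constant term of the characteristic power series in terms of the real subfield. The method applies to CM fields of large local degree, and gives a second criterion that requires no $p$-th roots of unity.

---

Let $p$ be an odd prime, let $K$ be a number field, and let $\tilde K$ be the compositum of its $\mathbb Z_p$-extensions. Put $\Gamma=\operatorname{Gal}(\tilde K/K)\simeq\mathbb Z_p^r$ and $\Lambda=\mathbb Z_p[[\Gamma]]$. The Galois group $X$ of the maximal unramified abelian pro-$p$-extension of $\tilde K$ is a finitely generated torsion $\Lambda$-module [G1]. We write $f$ for its characteristic power series and $f(0)\in\mathbb Z_p$ for the augmentation of $f$.

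**Conjecture** (Greenberg [G3]). *The module $X$ is pseudo-null. Equivalently, $f(0)$ is a unit.*

McCallum [Mc] treated $K=\mathbb Q(\mu_p)$ when the $p$-class group has order $p$ and the $p$-torsion of the local units modulo the global units also has order $p$. Marshall [Mar] studied the passage up the cyclotomic tower. Cup product criteria were found by McCallum and Sharifi [MS] and by Sharifi [S], who verified the conjecture for $\mathbb Q(\mu_p)$ with $p<1000$. All these fields have one prime above $p$.

The closest results with several primes are those of Minardi [Mi], Itoh [It] and Fujii [F], for CM fields in which $p$ splits completely and does not divide the class number. Fujii also assumes Leopoldt's conjecture and the vanishing of the Iwasawa invariants of the real subfield. Our first theorem allows any number of primes and any minus class group.

**Theorem 1.** *Let $K=\mathbb Q(\mu_m)$, and let $p$ be an odd prime dividing $m$. Suppose that*

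1. *$p$ does not divide the class number of $\mathbb Q(\mu_{mp})^+$;*
2. *$[\mathbb Q_p(\mu_m):\mathbb Q_p]\ge 25$.*

*Then $X$ is pseudo-null.*

Condition (2) is automatic for $p\ge29$, and it excludes only finitely many pairs $(m,p)$ in all. If $K^+$ has one prime above $p$, then (1) just says that $p$ does not divide the class number of $K^+$ ([W], Theorem 10.4). For $m=p$ this is Vandiver's conjecture, which follows from McCallum's first hypothesis. The primes below $29$ are regular, so his theorem on $\mathbb Q(\mu_p)$ is included. An example with two primes above $p$ and nontrivial $p$-class group is $m=111$, $p=37$, where $K^+$ has class number one [L].

Theorem 1 comes from a bound that is valid whether or not (1) holds. Let $\Gamma_c=\operatorname{Gal}(K(\mu_{p^\infty})/K)$. Let $Z$ be the Galois group of the maximal unramified abelian pro-$p$-extension of $K(\mu_{p^\infty})^+$ in which all primes above $p$ split completely.

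**Theorem 2.** *Let $K=\mathbb Q(\mu_m)$, and let $p$ be an odd prime dividing $m$ and satisfying (2). Then $f(0)$ divides the integer*
$$|Z_{\Gamma_c}|\cdot|Z(-1)_{\Gamma_c}|.$$

When the primes above $p$ split in $K/K^+$, there is also a criterion that does not mention the cyclotomic tower. For a CM field $K$, let $K_a$ be the compositum of its anticyclotomic $\mathbb Z_p$-extensions, and let $H$ be its Hilbert $p$-class field.

**Theorem 3.** *Let $K$ be a CM field. Suppose that*

1. *each prime $v$ of $K^+$ above $p$ splits in $K$ and has $[K_v^+:\mathbb Q_p]\ge25$;*
2. *for some such $v$, some unit of $K^+$ is not a root of unity times a $p$-th power in $K^+_v$.*

*Then $f(0)$ divides $[H:H\cap K_a]$. In particular, $X$ is pseudo-null if $H\subset K_a$.*

We have not been able to remove hypothesis (1) from Theorem 1, even for $m=p$. When it fails, we prove only the bound in Theorem 2.

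The proofs rest on the following observation. A character of finite order that is trivial on the decomposition group of a prime above $p$ is, as a rule, a zero of the Fitting ideal of the second Iwasawa cohomology group. Transcendence theory shows that these zeros survive division by $f$, and they then account for a large part of a class number, leaving little for $f(0)$.

The idea of using the inclusion $H\subset\tilde K$ comes from [Mc], and the use of cup products to first order from [MS] and [S]. The norm argument in Section 2 is akin to Suzuki's generalization of Hilbert's Theorem 94 [Su]. Our use of Roy's theorem follows its applications to $p$-adic regulators in [R] and [Mak].

## 1. The Fitting Ideal of $H^2$

From now on $K$ is a CM field with complex conjugation $c$, and $S$ is the set of its primes above $p$. The letter $v$ denotes a prime of $K^+$ above $p$, and $d_v=[K_v^+:\mathbb Q_p]$. We assume throughout that $K$ is of one of two types:

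* *split type*: every $v$ splits in $K$ and has $d_v\ge25$;
* *non-split type*: no $v$ splits in $K$, and every $d_v\ge4$.

Write $\Gamma=\Gamma^+\times\Gamma^-$ for the decomposition under $c$, so that $\Gamma^-=\operatorname{Gal}(K_a/K)$. Fix $\overline{\mathbb Q}\subset\Omega=\overline{\mathbb Q}_p$, and put $V=\operatorname{Hom}(\Gamma,\Omega)=V^+\oplus V^-$.

For $\mathfrak p\in S$, let $\Sigma_{\mathfrak p}$ be the set of embeddings $K\to\overline{\mathbb Q}$ that induce $\mathfrak p$. Let $U_v$ be the $d_v$-dimensional space of functions
$$s:\bigcup_{\mathfrak p\mid v}\Sigma_{\mathfrak p}\to\overline{\mathbb Q},\qquad s(\sigma c)=-s(\sigma).$$
The real units have finite index in $\mathcal O_K^\times$. So class field theory gives an isomorphism $s\mapsto\chi_s$ from $\bigoplus_vU_v\otimes\Omega$ to $V^-$, characterized by
$$\chi_s(\operatorname{rec}_{\mathfrak p}x)=\sum_{\sigma\in\Sigma_{\mathfrak p}}s(\sigma)\log_p\sigma x\qquad(x\in\mathcal O_{K_{\mathfrak p}}^\times).\tag{1}$$
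The image $V_v$ of $U_v\otimes\Omega$ consists of the elements of $V^-$ that are unramified outside $v$. Thus $V_v=\operatorname{Hom}(Q_v,\Omega)$ for a quotient $Q_v\simeq\mathbb Z_p^{d_v}$ of $\Gamma^-$.

Let $G$ be the Galois group of the maximal extension of $K$ unramified outside $p$. For a $\Lambda$-module $N$, let $N^\sharp$ denote $N$ with $g\in G$ acting through the inverse of its image in $\Gamma$. Define
$$M=H^2(G,\Lambda^\sharp(1))=\varprojlim_FH^2(\mathcal O_F[1/p],\mathbb Z_p(1)),$$
where $F$ runs over the finite extensions of $K$ in $\tilde K$.

We use two standard facts (see [NSW], Chapter VIII, §3). First, $G$ has $p$-cohomological dimension at most $2$, and its cohomology with finite $p$-primary coefficients is finite. Hence $M$ is finitely generated, and
$$H^2(G,N^\sharp(1))=M\otimes_\Lambda N\tag{2}$$
for finitely generated $N$. By choosing lattices, we may also apply (2) to finite-dimensional continuous representations of $\Gamma$ over $\Omega$.

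Second, let $K\subset F\subset\tilde K$, and let $Q=\operatorname{Gal}(F/K)$ have decomposition groups $Q_{\mathfrak p}$. Kummer theory and the local invariants of the Brauer group give an exact sequence
$$0\to X'(F)\to M\otimes_\Lambda\mathbb Z_p[[Q]]\to\bigoplus_{\mathfrak p\in S}\mathbb Z_p[[Q/Q_{\mathfrak p}]]\to\mathbb Z_p\to0.\tag{3}$$
Here $X'(F)$ is the Galois group of the maximal unramified abelian pro-$p$-extension of $F$ in which the primes above $p$ split completely.

By (1), each decomposition group $\Gamma_{\mathfrak p}$ has rank at least $2$. So $\bigoplus\mathbb Z_p[[\Gamma/\Gamma_{\mathfrak p}]]$ is pseudo-null, and so is its quotient $\ker(X\to X'(\tilde K))$. It follows from (3) that $M$ is torsion with characteristic power series $f$. Localizing at the primes of height one, we see that $f$ is the greatest common divisor of the Fitting ideal of $M$. We may therefore write
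$$\operatorname{Fitt}_\Lambda(M)=fJ,\qquad J\subset\Lambda.$$

Let $\psi:\Gamma\to\overline{\mathbb Q}^\times$ be a character of finite order. Let $\mathcal P$ be the ring of formal power series on $V$, with maximal ideal $\mathfrak n$. Taylor expansion at $\psi$ is the ring homomorphism
$$\tau_\psi:\Lambda\to\mathcal P,\qquad \tau_\psi(\gamma)(\chi)=\psi(\gamma)\exp\chi(\gamma).$$
If $\gamma_i=1+T_i$ is a basis of $\Gamma$, the derivations $\partial_i=(1+T_i)\,\partial/\partial T_i$ of $\Lambda$ correspond to the partial derivatives on $V$. We say that $a\in\Lambda$ *vanishes to order $n$ at $\psi$* if $\tau_\psi(a)\in\mathfrak n^n$.

Let $L_\psi$ be the field cut out by $\psi$, and let $S_\psi\subset S$ be the set of primes that split completely in it. For each $\mathfrak p\in S_\psi$, choose a prime of $L_\psi$ above $\mathfrak p$, and hence an embedding $L_\psi\subset K_{\mathfrak p}$. Let $E_\psi\subset E'_\psi$ be the $\psi$-eigenspaces of $\mathcal O_{L_\psi}^\times\otimes\overline{\mathbb Q}$ and $\mathcal O_{L_\psi}[1/p]^\times\otimes\overline{\mathbb Q}$. For $\mathfrak p\in S_\psi$ we have a bilinear pairing
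$$V\times E'_\psi\to\Omega,\qquad\langle\chi,u\rangle_{\mathfrak p}=\chi(\operatorname{rec}_{\mathfrak p}u).$$
Put $S_\psi^*=S_\psi$ if $\psi\ne1$, and let $S_1^*$ be $S$ with any one prime removed. Put $n_\psi=|S_\psi^*|$.

**Lemma 4.** *Let $n=n_\psi$.*

1. *Every element of $fJ$ vanishes to order $n$ at $\psi$.*
2. *Given $u_1,\dots,u_n\in E'_\psi$, there is $b\in\tau_\psi(J)\mathcal P$ such that*
$$\tau_\psi(f)\,b\equiv\det\big(\langle\,\cdot\,,u_i\rangle_{\mathfrak p}\big)_{\mathfrak p\in S^*_\psi,\ 1\le i\le n}\pmod{\mathfrak n^{n+1}}.$$

*Proof.* Regard $\mathcal P$ and $\Omega_\psi=\mathcal P/\mathfrak n$ as $\Lambda$-algebras through $\tau_\psi$. The class group of $L_\psi$ is finite. So (2) and (3) show that localization is an isomorphism
$$M\otimes\Omega_\psi=H^2(G,\Omega_\psi^\sharp(1))\simeq\bigoplus_{\mathfrak p\in S_\psi^*}H^2(K_{\mathfrak p},\Omega(1))=\Omega^n.$$
Lift the standard basis to generators $m_{\mathfrak p}$ of $M\otimes\mathcal P$. Every relation among them has coefficients in $\mathfrak n$. Fitting ideals commute with base change, so the first assertion follows.

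Kummer theory identifies $H^1(G,\Omega_\psi^\sharp(1))$ with $E'_\psi\otimes\Omega$. The sequence $0\to\mathfrak n/\mathfrak n^2\to\mathcal P/\mathfrak n^2\to\Omega_\psi\to0$ therefore gives an exact sequence
$$E'_\psi\otimes\Omega\xrightarrow{\ \delta\ }M\otimes\mathfrak n/\mathfrak n^2\to M\otimes\mathcal P/\mathfrak n^2.$$
Up to sign, $\delta$ is cup product with the homomorphism $G\to\Gamma\to V^*=\mathfrak n/\mathfrak n^2$. By local class field theory, the invariant of $\delta(u)$ at $\mathfrak p$ is $\langle\,\cdot\,,u\rangle_{\mathfrak p}$, up to a fixed sign. Thus each $u\in E'_\psi$ gives a relation
$$\sum_{\mathfrak p} r_{\mathfrak p}m_{\mathfrak p}=0,\qquad r_{\mathfrak p}\equiv\langle\,\cdot\,,u\rangle_{\mathfrak p}\pmod{\mathfrak n^2}.$$
The determinant of $n$ such relations lies in $\tau_\psi(fJ)\mathcal P$. $\square$

Call $\psi$ *good* if every element of $J$ vanishes to order $n_\psi$ at $\psi$. By the lemma, $\psi$ is good whenever $\psi(f)\ne0$.

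## 2. A Bound for the Constant Term

For a $\mathbb Z_p$-extension $F/K$, let $F^*$ be the maximal abelian pro-$p$-extension of $K$ that is unramified over $F$ and in which the primes of $F$ above $p$ split completely. Thus
$$\operatorname{Gal}(F^*/F)=X'(F)_{\operatorname{Gal}(F/K)}.$$

**Proposition 5.** *Let $F/K$ be a $\mathbb Z_p$-extension in which no prime of $S$ splits completely, and suppose that $F^*/F$ is finite. Let $F\subset L\subset F^*\cap\tilde K$, and suppose that every character of $\operatorname{Gal}(L/K)$ of finite order is good. Then $f(0)$ divides $[F^*:L]$.*

*Proof.* Put $B=\operatorname{Gal}(L/F)$, and write $\operatorname{Gal}(L/K)=B\times\gamma^{\mathbb Z_p}$. Its Iwasawa algebra is $\mathbb Z_p[B][[T]]$, where $\gamma=1+T$. The decomposition group of $\mathfrak p\in S$ is nontrivial and meets $B$ trivially. It therefore has a generator $\beta_{\mathfrak p}^{-1}\gamma^{e_{\mathfrak p}}$, with $\beta_{\mathfrak p}\in B$ and $e_{\mathfrak p}$ a power of $p$. Consider the distinguished polynomial
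$$P=\prod_{\mathfrak p\in S}\big((1+T)^{e_{\mathfrak p}}-\beta_{\mathfrak p}\big)$$
over the local ring $\mathbb Z_p[B]$.

We denote the result of applying a character $\eta$ of $B$ by a subscript $\eta$. The roots of $P_\eta$ have the form $\psi(\gamma)-1$, where $\psi$ is a character of finite order extending $\eta$. The multiplicity of such a root is $|S_\psi|$.

Let $b\in J$, and use the same letter for its image in $\mathbb Z_p[B][[T]]$. Since every $\psi$ is good, $P_\eta$ divides $b_\eta$ for $\eta\ne1$, and $P_1$ divides $Tb_1$. The remainder in the Weierstrass division of $Tb$ by $P$ is thus killed by every $\eta$. Hence
$$Tb=Pq,\qquad q\in\mathbb Z_p[B][[T]].$$
Moreover, $T$ divides $q_\eta$ for $\eta\neq1$. So $q(0)\in\mathbb Z_p[B]$ is a multiple of the norm element of $B$, and
$$|B|\text{ divides }q_1(0).\tag{4}$$

We now choose $b$. By (3), $M\otimes\mathbb Z_p[[T]]$ is an extension of a module $Y$ by $X'(F)$. The module $Y$ is free over $\mathbb Z_p$, and $T$ acts on it with characteristic polynomial $P_1/T$. This polynomial lies in the Fitting ideal of $Y$. The Fitting ideal of $X'(F)$ contains an element $h$ with $h(0)=[F^*:F]$. Therefore some $fb\in fJ$ has image $hP_1/T$ in $\mathbb Z_p[[T]]$.

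For this $b$ we obtain $f(0)q_1(0)=[F^*:F]$, and the proposition follows from (4). $\square$

## 3. Logarithms of Units

Call a character of $\Gamma$ *even* if it is trivial on $\Gamma^-$. In this section we prove that all other characters of finite order are good.

Let $\mathcal L\subset\Omega$ be the $\overline{\mathbb Q}$-span of $1$ and the $p$-adic logarithms of algebraic numbers. We need the following results, which are also recalled in [Mak], §2.

**Theorem 6** (Brumer [B]; Roy [R], Corollaries 1 and 2).

1. *The map $\log_p:\overline{\mathbb Z}^\times\otimes\overline{\mathbb Q}\to\Omega$ is injective.*
2. *Let $R\times E\to\mathcal L$ be a bilinear pairing of nonzero finite-dimensional $\overline{\mathbb Q}$-spaces, and let $\theta>0$. Suppose that, for every subspace $R'\subset R$, the annihilator of $R'$ in $E$ has codimension at least $\theta\dim R'$. Then the rank of the pairing over $\Omega$ is at least $\frac{\theta}{1+\theta}\dim R$.*
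3. *A $2\times3$ matrix with entries in $\mathcal L$ has rank $2$ if its rows, and also its columns, are linearly independent over $\overline{\mathbb Q}$.*

Fix a character $\psi$ of finite order that is not even. Let $I$ be the $\overline{\mathbb Q}$-space generated by symbols $[\sigma]$, for $\sigma:L_\psi\to\overline{\mathbb Q}$, subject to
$$[\sigma h]=\psi(h)[\sigma]\qquad(h\in\operatorname{Gal}(L_\psi/K)).$$
A basis is obtained by choosing one extension of each embedding of $K$. The group $G_{\mathbb Q}$ acts linearly on $I$ by composition. The pairing
$$\Phi:I\times E_\psi\to\overline{\mathbb Z}^\times\otimes\overline{\mathbb Q},\qquad\Phi([\sigma],u)=\sigma u,$$
is $G_{\mathbb Q}$-equivariant in its first variable, for the action on $\overline{\mathbb Z}^\times$. Put $\ell=\log_p\circ\,\Phi$.

**Lemma 7.** *Let $R'\subset I$ be a subspace, and let $I'$ be the $G_{\mathbb Q}$-submodule it generates. The annihilator of $R'$ under $\ell$ has codimension at least $\frac12\dim I'$ in $E_\psi$.*

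*Proof.* If $\ell(R',u)=0$, then $\Phi(R',u)=0$ by Theorem 6(1), and hence $\Phi(I',u)=0$.

Embed $\overline{\mathbb Q}$ in $\mathbb C$, and let $j\in G_{\mathbb Q}$ be the resulting complex conjugation. Since $\psi\ne1$, Dirichlet's unit theorem shows that composing $\Phi$ with $\log|\cdot|$ gives a perfect pairing between $(I/(j-1)I)\otimes\mathbb C$ and $E_\psi\otimes\mathbb C$. So the codimension in question is at least $\dim (I')^{j=1}$. It remains to show that $j$ has trace zero on $I'$.

Let $K'$ be the Galois closure of $K$. It is a CM field, so $j$ is central in $\operatorname{Gal}(K'/\mathbb Q)$. The group $G_{K'}$ acts on $[\sigma]$ through the character $\psi_\sigma(g)=\psi(\sigma^{-1}g\sigma)$. Conjugation by $j$ carries $\psi_\sigma$ to $(\psi^c)_\sigma$, where $\psi^c=\psi\circ c$.

If these two characters of $G_{K'}$ were equal, the field cut out by $\psi^c/\psi$ would embed in $K'$. But that field is dihedral over $K^+$ of degree $2p^i$ with $i\ge1$, so no lift of $c$ is central in its Galois group. Hence $j$ permutes the $G_{K'}$-isotypic components of $I'$ without fixing any, and its trace is zero. $\square$

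Let $D\subset G_{\mathbb Q}$ be the decomposition group determined by $\overline{\mathbb Q}\subset\Omega$. It permutes each $\Sigma_{\mathfrak p}$ transitively, and so acts linearly on $U_v$. In the split case we use this action to increase the value of $\theta$ that Lemma 7 provides.

**Lemma 8.** *Suppose that every $d_v\ge25$. There are $x\in\overline{\mathbb Q}[D]$ and subspaces $R_v\subset U_v$ of dimension $5$ such that, for every $v$,*
$$\dim(R_v+xR_v+\dots+x^4R_v)=25.$$

*Proof.* The group $D$ acts through a finite quotient, whose group algebra is a product of matrix algebras. Choose $x$ diagonal in each factor, with all its diagonal entries distinct.

Let the irreducible constituents of $U_v$ have dimensions $a_i$ and multiplicities $b_i$. By transitivity $U_v$ is a cyclic module, so $b_i\le a_i$. It follows that $U_v$ contains $25$ independent eigenvectors of $x$ among which no eigenvalue occurs more than five times. This is clear if all $b_i\le5$. Otherwise we can find them in a single isotypic component with $a_i\ge b_i>5$.

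List these vectors with equal eigenvalues adjacent, and divide them into five sets according to their positions modulo $5$. Each set has five distinct eigenvalues. Let $R_v$ be spanned by the sums of the five sets. The assertion follows from the Vandermonde determinant. $\square$

**Proposition 9.** *If $\psi$ has finite order and is not even, then $\psi(f)\neq0$.*

*Proof.* If $S_\psi$ is empty, this follows from Lemma 4(2) with $n=0$. So assume that it is not.

Let $\mathfrak p\in S_\psi$ lie above $v$. Each $\sigma\in\Sigma_{\mathfrak p}$ has a unique extension $\tilde\sigma$ to $L_\psi$ that induces the chosen prime. Define
$$i_{\mathfrak p}:U_v\to I,\qquad i_{\mathfrak p}(s)=\sum_{\sigma\in\Sigma_{\mathfrak p}}s(\sigma)[\tilde\sigma].$$
These maps are injective and $D$-equivariant, and their images are independent. If $s=(s_v)$ and $u\in E_\psi$, then (1) gives
$$\langle\chi_s,u\rangle_{\mathfrak p}=\ell(i_{\mathfrak p}(s_v),u).$$

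Let $S'\subset S_\psi$ have $k\ge1$ elements, and let $\lambda\in(\Omega^\times)^{S'}$. We claim that the linear map
$$V^-\to\operatorname{Hom}(E_\psi,\Omega),\qquad\chi\mapsto\sum_{\mathfrak p\in S'}\lambda_{\mathfrak p}\langle\chi,\cdot\,\rangle_{\mathfrak p}\tag{5}$$
has rank greater than $k$. Note that $\lambda$ need not be algebraic.

For split type, take the $R_v$ of Lemma 8. For non-split type, take any subspaces $R_v\subset U_v$ of dimension $4$. Put
$$R=\bigoplus_{\mathfrak p\in S'}i_{\mathfrak p}(R_v),$$
where $v$ lies below $\mathfrak p$, and let $R_0\subset R\otimes\Omega$ be the left kernel of $\ell$. Let $R_1$ be the sum of the $R_v\otimes\Omega$ over the primes $v$ below $S'$. On $R_1$, the map (5) is the composite of the injection
$$R_1\to R\otimes\Omega,\qquad s\mapsto\sum_{\mathfrak p\in S'}\lambda_{\mathfrak p}i_{\mathfrak p}(s_v),$$
with $\ell$. So its rank is at least $\dim R_1-\dim R_0$.

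For split type, the $G_{\mathbb Q}$-module generated by a subspace $R'\subset R$ contains $R'+xR'+\dots+x^4R'$, which has dimension $5\dim R'$. By Lemma 7 we may apply Theorem 6(2) with $\theta=5/2$. This gives $\dim R_0\le\frac27\cdot5k$. At least $k/2$ primes lie below $S'$, so the rank of (5) is at least
$$\frac{5k}2-\frac{10k}7=\frac{15k}{14}>k.$$
For non-split type we may take $\theta=1/2$. Then $\dim R_0\le\frac23\cdot4k$ and $\dim R_1=4k$, so the rank is at least $4k/3>k$. This proves the claim.

The kernel of (5) thus has codimension at least $k+1$, while $\lambda$, up to scalars, ranges over a variety of dimension $k-1$. Take the union over all $\lambda$ and $S'$. We find that the set of $\chi\in V^-$ for which the functionals $\langle\chi,\cdot\,\rangle_{\mathfrak p}$, $\mathfrak p\in S_\psi$, are dependent on $E_\psi$ has codimension at least $2$.

The determinants of Lemma 4(2), restricted to $V^-$, are therefore not all zero and have no nonconstant common factor. By that lemma, the lowest homogeneous term of $\tau_\psi(f)|_{V^-}$ divides each of them. It is therefore a nonzero constant. $\square$

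## 4. Even Characters

Lemma 7 is not available for even characters. We reach these along families of characters to which Proposition 9 applies.

**Lemma 10.** *Let $\psi$ have finite order, and let $Q\ne0$ be a torsion-free quotient of $\Gamma^-$. Suppose that $k$ primes of $S_\psi$ have trivial decomposition group in $Q$. Then, for every $b\in\tau_\psi(J)\mathcal P$, all derivatives of $b$ of order less than $k$ vanish on the subspace $\operatorname{Hom}(Q,\Omega)$ of $V$.*

*Proof.* Let $a\in\Lambda$ be obtained from an element of $J$ by applying fewer than $k$ of the derivations $\partial_i$. By the Leibniz rule, it suffices to show that $\tau_\psi(a)$ vanishes on $\operatorname{Hom}(Q,\Omega)$. The restriction of $\tau_\psi$ to this subspace factors through
$$\Lambda\to\mathbb Z_p[\psi][[Q]],\qquad\gamma\mapsto\psi(\gamma)\bar\gamma.$$
We show that the image $\bar a$ of $a$ is zero.

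For all characters $\phi$ of $Q$ of finite order, with at most one exception, $\psi\phi$ is not even. It is then good by Proposition 9, and $n_{\psi\phi}\ge k$, so $\phi(\bar a)=0$. Multiply $\bar a$ by a nonzero element that vanishes at the exceptional character. The product is killed by every character of finite order, so it is zero. Since $\mathbb Z_p[\psi][[Q]]$ is a domain, $\bar a=0$. $\square$

**Proposition 11.** *Let $\psi$ be an even character of finite order. If $\psi=1$ or $S_\psi\ne S$, then $\psi$ is good.*

*Proof.* The set $S_\psi$ is stable under $c$. If $\psi\ne1$, choose $v$ lying below no prime of $S_\psi$. If $\psi=1$, choose any $v$. Let $S'$ be the set of primes in $S_\psi$ not above $v$. Each $\mathfrak q\in S'$ is unramified in $Q_v$, and its Frobenius element defines a linear form $y_{\mathfrak q}$ on $V_v$.

*Non-split type.* Here $|S'|=n_\psi$. The Frobenius element of $\mathfrak q\in S'$ in $Q_v$ is both fixed and inverted by $c$, so it is trivial. Lemma 10, with $Q=Q_v$, shows that $\psi$ is good.

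*Split type.* We show that $\psi(f)\ne0$. Let $\mathfrak p$ and $\bar{\mathfrak p}$ be the primes above $v$.

First, each $y_{\mathfrak q}$ is nonzero. Indeed, let $\pi$ generate a power of $\mathfrak q$. By (1) and the reciprocity law, $y_{\mathfrak q}(\chi_s)$ is a nonzero constant multiple of
$$\sum_{\sigma\in\Sigma_{\mathfrak p}}s(\sigma)\log_p\sigma(\pi/\bar\pi),$$
and $\pi/\bar\pi$ is a unit at $\mathfrak p$ that is not a root of unity.

Suppose that exactly $k$ of these forms are proportional to $y_{\mathfrak q}$. Apply Lemma 10 to the largest torsion-free quotient of $Q_v$ in which the Frobenius element of $\mathfrak q$ is trivial. It shows that $y_{\mathfrak q}^k$ divides $b|_{V_v}$ for every $b\in\tau_\psi(J)\mathcal P$. Hence
$$y=\prod_{\mathfrak q\in S'}y_{\mathfrak q}\quad\text{divides}\quad b|_{V_v}.\tag{6}$$

For $\mathfrak q\in S'$, let $\operatorname{ord}_{\mathfrak q}$ be the valuation at the chosen prime of $L_\psi$ above $\mathfrak q$. On $V_v$ we have $\langle\,\cdot\,,u\rangle_{\mathfrak q}=\operatorname{ord}_{\mathfrak q}(u)\,y_{\mathfrak q}$. Project a generator of a power of that prime to $E'_\psi$ and rescale. This gives $\pi_{\mathfrak q}\in E'_\psi$ with $\operatorname{ord}_{\mathfrak q}\pi_{\mathfrak q}=1$ and $\operatorname{ord}_{\mathfrak q'}\pi_{\mathfrak q}=0$ for $\mathfrak q'\ne\mathfrak q$.

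If $\psi\ne1$, apply Lemma 4(2) to the $\pi_{\mathfrak q}$. The determinant restricts to $y$ on $V_v$. By (6) we may cancel $y$, and we conclude that $\psi(f)\ne0$.

If $\psi=1$, take $S_1^*=S'\cup\{\mathfrak p\}$, and apply Lemma 4(2) to the $\pi_{\mathfrak q}$ and a unit $u$ of $K$. The determinant restricts to $y\langle\,\cdot\,,u\rangle_{\mathfrak p}$. Cancelling $y$, we obtain a power series $b'$ on $V_v$ such that
$$\tau_1(f)\,b'\equiv\langle\,\cdot\,,u\rangle_{\mathfrak p}\pmod{\mathfrak n^2}.$$
Suppose that $f(0)=0$. Then each form $\langle\,\cdot\,,u\rangle_{\mathfrak p}$ on $V_v$ is a multiple of the linear term of $\tau_1(f)$. So the matrix $(\log_p\sigma u)$, for $\sigma\in\Sigma_{\mathfrak p}$ and $u\in\mathcal O_K^\times$, has rank at most one.

Choose distinct $\sigma_1,\sigma_2\in\Sigma_{\mathfrak p}$. They are distinct on $K^+$, and there is $\xi\in\Omega$ with $\log_p\sigma_2u=\xi\log_p\sigma_1u$ for every unit $u$. If $\xi$ were algebraic, Theorem 6(1) would give the same relation between $\log|\sigma_2u|$ and $\log|\sigma_1u|$. This contradicts Dirichlet's theorem, because $[K^+:\mathbb Q]>2$. So $\xi$ is transcendental. But then three independent units give a $2\times3$ matrix of rank one, whose rows are independent over $\overline{\mathbb Q}$ and whose columns are independent by Theorem 6(1). This contradicts Theorem 6(3). $\square$

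## 5. The Main Theorem

Let $K_c/K$ be the cyclotomic $\mathbb Z_p$-extension, with group $\Gamma_c$, and put $Z=X'(K_c)^+$. As $p$ is odd, this agrees with the notation of the introduction.

The group $\operatorname{Gal}(K_c^*/K_c)=X'(K_c)_{\Gamma_c}$ is Jaulent's logarithmic class group [J]. Its finiteness is the Gross–Kuz'min conjecture, which Greenberg proved for abelian $K$ [G2]. Put
$$L_c=K_c\cdot(K_c^*\cap K_a).$$
The next lemma is a form of the classical reflection principle.

**Lemma 12.** *Suppose that $\mu_p\subset K$ and that $K_c^*/K_c$ is finite. Then $Z(-1)_{\Gamma_c}$ is finite, and $[K_c^*:L_c]$ divides $|Z_{\Gamma_c}|\cdot|Z(-1)_{\Gamma_c}|$.*

*Proof.* Take $F=K_c$ in (3) and twist by $\mathbb Z_p(-1)$. The last two terms then have no $\Gamma_c$-invariants. Taking coinvariants, and using (2) and its local analogue, we get an exact sequence
$$0\to X'(K_c)(-1)_{\Gamma_c}\to H^2(G,\mathbb Z_p)\to\bigoplus_{\mathfrak p\in S}H^2(K_{\mathfrak p},\mathbb Z_p),$$
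compatible with $c$. The minus part of its first term is $Z(-1)_{\Gamma_c}$. This is finite, because $H^2(G,\mathbb Q_p)$ is dual to the Leopoldt kernel in $\mathcal O_K^\times\otimes\mathbb Q_p$, on which $c$ acts trivially.

Let $C$ be the group of characters of $\operatorname{Gal}(K_c^*/K)^-$, viewed inside $H^1(G,\mathbb Q_p/\mathbb Z_p)^-$. Let $\delta:C\to H^2(G,\mathbb Z_p)^-$ be the connecting map. Its kernel consists of the characters that factor through $\Gamma^-$, so it has order $[L_c:K_c]$. Hence
$$[K_c^*:L_c]=|Z_{\Gamma_c}|\cdot|\delta(C)|.$$
The decomposition groups above $p$ in $\operatorname{Gal}(K_c^*/K)$ are isomorphic to $\mathbb Z_p$. So each element of $C$ lifts locally to a homomorphism into $\mathbb Q_p$. Therefore $\delta(C)$ is locally trivial, and lies in $Z(-1)_{\Gamma_c}$. $\square$

**Theorem 13.** *Let $K$ be a CM field of split or non-split type. Suppose that*

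1. *some prime of $K$ above $p$ does not split in $K_c$;*
2. *$K$ satisfies the Gross–Kuz'min conjecture.*

*Then $f(0)$ divides $[K_c^*:L_c]$. If moreover $\mu_p\subset K$, then $f(0)$ divides $|Z_{\Gamma_c}|\cdot|Z(-1)_{\Gamma_c}|$, so that $X$ is pseudo-null when $Z=0$.*

*Proof.* Let $\psi$ be a character of $\operatorname{Gal}(L_c/K)$ of finite order. If $\psi$ is not even, it is good by Proposition 9. If it is even, it factors through $\Gamma_c$. The first hypothesis then gives $\psi=1$ or $S_\psi\ne S$, so $\psi$ is good by Proposition 11. Now apply Proposition 5 with $F=K_c$ and $L=L_c$, and then Lemma 12. $\square$

*Proof of Theorem 2.* Since $K$ is Galois over $\mathbb Q$, either all the primes $v$ split in $K$ or none does. Put $d=[\mathbb Q_p(\mu_m):\mathbb Q_p]\ge25$. Then $d_v=d$ in the first case and $d_v=d/2$ in the second, so $K$ is of one of our two types. The primes above $p$ are totally ramified in $K_c/K$, and the Gross–Kuz'min conjecture holds because $K$ is abelian. So Theorem 13 applies. $\square$

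*Proof of Theorem 1.* Let $W$ be the unramified Iwasawa module of $K_c^+/K^+$. Every prime above $p$ is totally ramified in this extension, and its first layer is $\mathbb Q(\mu_{mp})^+$. The $p$-class group of that layer therefore surjects onto
$$W/(1+\gamma+\dots+\gamma^{p-1})W,$$
where $\gamma$ generates $\Gamma_c$ ([W], §13.3). By hypothesis this quotient is zero, so $W=0$ by Nakayama's lemma. Since $Z$ is a quotient of $W$, Theorem 2 shows that $f(0)$ is a unit. $\square$

*Proof of Theorem 3.* Let $v$ and $u$ be the prime and the unit in the second hypothesis, and let $\mathfrak p,\bar{\mathfrak p}$ lie above $v$. Let $\mathcal U\simeq\mathbb Z_p^{d_v}$ be $\mathcal O_{K_{\mathfrak p}}^\times$ modulo torsion. By (1), the reciprocity map identifies $\operatorname{Hom}(Q_v,\mathbb Q_p)$ with $\operatorname{Hom}(\mathcal U,\mathbb Q_p)$.

The elements $\chi\in\operatorname{Hom}(\mathcal U,\mathbb Z_p)$ with $\chi(u)\in\mathbb Z_p^\times$ form a nonempty open set. Choose one at which none of the nonzero forms $y_{\mathfrak q}$, for $\mathfrak q\in S$ not above $v$, vanishes. It cuts out a $\mathbb Z_p$-extension $F\subset K_a$, unramified outside $v$, in which no prime of $S$ splits completely.

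The inertia groups of $\mathfrak p$ and $\bar{\mathfrak p}$ in $\operatorname{Gal}(F^*/K)$ inject into $\operatorname{Gal}(F/K)$. By the choice of $\chi$, and because $u$ is real, they are generated by $\operatorname{rec}_{\mathfrak p}u$ and $\operatorname{rec}_{\bar{\mathfrak p}}u$. No other prime ramifies in $F^*/K$, so these two elements are inverse to each other by the reciprocity law. The two inertia groups thus coincide, and their fixed field lies in $H$. Since they meet $\operatorname{Gal}(F^*/F)$ trivially, we get $F^*\subset FH$. In particular, $F^*/F$ is finite.

Put $L=F^*\cap K_a$. The only even character of $\operatorname{Gal}(L/K)$ is the trivial one, so all its characters of finite order are good, by Propositions 9 and 11. By Proposition 5, $f(0)$ divides $[F^*:L]=[F^*K_a:K_a]$. This in turn divides $[HK_a:K_a]=[H:H\cap K_a]$. $\square$
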